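\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathop{\mathbb E}}
\newcommand\pr{\mathop{\bf Pr}}
\newcommand\poly{{\rm poly}}
\newcommand\wt{{\rm wt}}
\newcommand\KL{{\rm KL}}
\let\eps=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\sc Proof:}}{\hfill$\Box$\medskip}

\title{Gaussian Concentration, Free Bits, and PCPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the Unique Games Conjecture, Samorodnitsky and Trevisan constructed PCPs whose soundness
error is doubly exponentially small in the number of free bits, and Bansal and Khot showed that
one free bit suffices for every constant error. Both constructions use the long code, which keeps the
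error above an inverse polylogarithm of the proof length $N$.

We obtain error $2^{-(\log N)^c}$ with one free bit, for an absolute constant $c>0$.
For every $k$, which may grow with $n$, SAT has a PCP of length $n^{\poly(k)}$ with one free bit,
completeness $1-1/k$, and soundness $2^{-k}$.

Our construction shows that, unless NP has quasi-polynomial time algorithms, one cannot efficiently find
an independent set of size $N/2^{(\log N)^c}$ in an $N$-vertex graph of fractional chromatic number
$2+(\log N)^{-c}$. Under the same assumption, Vertex Cover is hard to approximate within $2-(\log N)^{-c}$,
and Odd Cycle Transversal and Feedback Arc Set are hard to approximate within $(\log N)^c$.
These three bounds match the known algorithms up to the exponent of the logarithm.

The only results about PCPs that we use are the PCP Theorem and the Parallel Repetition Theorem.
The main step is a concentration theorem for Lipschitz functions on a metric space built from an
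unsatisfiable formula.
\end{abstract}

\section{Introduction}

We study how small the error of a probabilistically checkable proof can be when the verifier has a
single free bit.

By the PCP Theorem \cite{AS98,ALMSS98}, satisfiability has proofs that a randomized verifier can check by
reading a few bits. The verifier has {\em completeness} $p$ if every satisfiable formula has a proof accepted
with probability at least $p$. It has {\em soundness} $p'$ if no proof for an unsatisfiable formula is accepted with
probability more than $p'$. It has $f$ {\em free bits} if, for every outcome of its coins, it accepts at most $2^f$
patterns of answers to its queries. Free bits govern the approximability of independent sets
\cite{FGLSS96,BGS98}. With $f=1$ and completeness close to 1, one gets graphs in which
an independent set containing almost half of the vertices is hidden, and the soundness limits the size of the independent
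sets that an algorithm can find.

The algorithms for such graphs are weak. Given an $N$-vertex graph with an independent set of size $(1/2-\eps)N$,
semidefinite programming finds one of size $N^{1-O(\eps)}$ \cite{KMS98,AK98}, and so it loses a polynomial factor.
As far as we know, no previous hardness result rules out losing only a polylogarithmic factor, for any
constant density of the hidden set. We show that a factor $2^{(\log N)^c}$ must be lost.

\subsection{Free Bits and the Long Code}

H\aa stad \cite{H99} showed that $f$ free bits suffice for soundness $2^{-\omega(f)}$. Samorodnitsky and Trevisan
\cite{ST06} analyzed the hypergraph test by means of Gowers uniformity. Under the Unique Games Conjecture
they obtained soundness about $2^{-2^f+f+1}$, and deduced that Independent Set is hard to approximate within
$\Delta/\poly\log \Delta$ in graphs of constant degree $\Delta$. Chan \cite{C16} proved the same trade-off without the conjecture.

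The case of one free bit is closely tied to Vertex Cover. Dinur and Safra \cite{DS05} proved that Vertex Cover is
NP-hard to approximate within $1.36$, and the 2-to-2 Games Theorem \cite{KMS23} raised this to $\sqrt2-\eps$.
Under the Unique Games Conjecture, Khot and Regev \cite{KR08} obtained $2-\eps$, and Bansal and Khot \cite{BK09}
obtained a PCP with one free bit, completeness $1-\eps$ and soundness $\eps$. The conjecture also excludes every constant
factor for Feedback Arc Set \cite{GHMRC11,S13}. A proof of the conjecture has recently been announced \cite{OAI26a},
and it makes these statements unconditional for every constant $\eps$.

The reductions from unique games do not reach very small errors. To get soundness $\delta$, they start from a game of soundness
$\delta^{\Omega(1)}$, whose alphabet must have size $\delta^{-\Omega(1)}$. They then encode each label by a long code, which is
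exponentially larger. Thus $\delta\geq 1/\poly\log N$, however efficient the game is. The conditional
polylogarithmic hardness of graph coloring due to Dinur and Shinkar \cite{DS10} stops at the same point.

Smaller errors are known in two neighboring settings. One may let the density of the hidden independent set tend to zero,
as in the work of Khot and Ponnuswami \cite{KP06}. One may also pass from graphs to hypergraphs, where the short code
\cite{BGHMRS15} leads to super-polylogarithmic hardness \cite{GHHSV17} and then to hardness $2^{(\log N)^{\Omega(1)}}$ \cite{KS17}.

\subsection{Concentration of Measure and Independent Sets}

There is a classical way to construct graphs that look almost bipartite and yet have only tiny independent sets.
Join two points of a high-dimensional sphere if they are nearly antipodal. If $A$ is independent, then the distance
from $A$ is a Lipschitz function that vanishes on $A$ and is large on $-A$. Lipschitz functions on the sphere are
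concentrated, so $A$ has exponentially small measure. Feige, Langberg and Schechtman \cite{FLS04} use graphs
of this type to prove integrality gaps.

We turn this construction into a reduction. From a formula we build a weighted metric space with an antipodal map,
divided into pieces that each carry a Gaussian measure. A satisfying assignment gives odd Lipschitz functions that are
far from zero on most of every piece. If the formula is unsatisfiable, every Lipschitz function is concentrated
on almost every piece.

\subsection{Our Results}

We write $\alpha(G)$ for the independence number of $G$ and $\chi_f(G)$ for its fractional chromatic number.
In the next three statements, $C$ is an absolute constant, $\phi$ is a 3CNF formula of size $n\geq2$, and the integer
$k\geq2$ is part of the input.

\begin{theorem}[Main]\label{th:main}
In deterministic time $n^{k^C}$ one can construct a graph $G$, with $N$ vertices, such that:
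\begin{enumerate}
\item If $\phi$ is satisfiable, then $\chi_f(G)\leq 2+1/k$, and $G$ becomes bipartite after deleting at most $N/k$ vertices.
\item If $\phi$ is unsatisfiable, then $\alpha(G)\leq 2^{-k}N$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:pcp}
Satisfiability has a non-adaptive PCP verifier that runs in time $n^{k^C}$, tosses at most $k^C\log n$ coins,
and has one free bit, completeness $1-1/k$ and soundness $2^{-k}$.
\end{theorem}

\begin{theorem}\label{th:digraph}
For $2\leq h\leq k$, in deterministic time $n^{k^C}$ one can construct a directed graph, with $N$ vertices, such that:
\begin{enumerate}
\item If $\phi$ is satisfiable, then all but $h^2N/k$ of the vertices can be divided into classes indexed by $\Z_h$, so that
every arc between these vertices goes from a class $t$ to the class $t+1$.
\item If $\phi$ is unsatisfiable, then every set of more than $2^{-k}N$ vertices contains a directed cycle of length $h$.
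\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There is a constant $c>0$ such that, unless ${\rm NP}\subseteq{\rm DTIME}(2^{\poly\log n})$, none of the following can be
done in deterministic quasi-polynomial time on $N$-vertex inputs.
\begin{enumerate}
\item Finding an independent set of size $N/2^{(\log N)^c}$ in a graph with $\chi_f\leq 2+(\log N)^{-c}$.
\item Coloring an $O(\log N)$-colorable graph with $2^{(\log N)^c}$ colors.
\item Approximating Vertex Cover within $2-(\log N)^{-c}$, or Vertex Cover in $h$-uniform hypergraphs within
$h-(\log N)^{-c}$, for any fixed $h\geq 2$.
\item Approximating Odd Cycle Transversal, Directed Feedback Vertex Set, or Feedback Arc Set within $(\log N)^c$.
\end{enumerate}
\end{corollary}

Vertex Cover can be approximated within $2-\Omega(1/\sqrt{\log N})$ \cite{K09}, Odd Cycle Transversal within $O(\sqrt{\log N})$
\cite{ACMM05}, and the two feedback problems within $O(\log N\log\log N)$ \cite{S95,ENSS98}. For these problems,
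only the exponent of the logarithm remains to be determined.

The proof has three ingredients. The first is a game with $r$ provers. There is a chain of $r$ views of the formula, each a
coarsening of the previous one. Prover $j$ sees every view except the $j$-th, and all the provers must agree.
We show that, for an unsatisfiable formula, they succeed with exponentially small probability, even if each may give a list of answers.

The second is a replacement for the long code. A point of our space is a function on partial assignments, obtained by adding one
{\em layer} for each view. A layer is a bounded function of a Gaussian linear form and has a short description.
The sum is typically of size $\Theta(1)$, but each layer is at most $1/\sqrt r$ everywhere. Hence any layer can be deleted,
and its view forgotten, by moving a short distance.

The third is the decoding. If a Lipschitz function is not concentrated, then a smoothed version of it has a large gradient with
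noticeable probability. Such a gradient correlates with a single partial assignment. The correlation survives the deletion of any one layer,
and this gives the provers a strategy.

The chain of views descends from the multilayered PCP of Dinur, Guruswami, Khot and Regev \cite{DGKR05}. Its random staircase shape
is borrowed from the fingerprinting codes of Boneh and Shaw \cite{BS98}. The analysis of the game uses insensitive sets, as in
\cite{P12}, and the entropy method for Brascamp--Lieb inequalities \cite{CC09}. The Gaussian estimates come from the
argument of Maurey and Pisier \cite{P86}.

Our contribution is the dependence on $k$. We claim no novelty for the hardness results with constant parameters. The release containing
\cite{OAI26a} also has results for individual problems, such as \cite{OAI26b,OAI26c}. We have not compared our proofs with those manuscripts, which may
use related devices. Our method also has limitations. The constant $c$ is very small, and the verifier makes many queries.
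The graphs in the first case of Theorem~\ref{th:main} have bounded fractional chromatic number, but we do not bound their chromatic number
by a constant, so we prove nothing about 3-colorable graphs.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the tools that we need. The $r$-prover game is analyzed in Section~\ref{sec:game}.
Section~\ref{sec:gradient} contains a lemma about Gaussian space and can be read on its own. The two are combined
into the concentration theorem in Section~\ref{sec:conc}. The graphs, the verifier and the applications are in Section~\ref{sec:pcp}.

\section{Preliminaries}\label{sec:prelim}

We write $[r]=\{1,\ldots,r\}$ and use $|v|$ for the Euclidean norm. Relative entropy is denoted by $\KL$ and
uses natural logarithms.

\subsection{The Clause-Variable Game}

Let $\phi$ be a 3CNF formula with three distinct variables in each clause. A {\em random pair} $(Q,x)$ consists of a uniformly
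random clause $Q$ and a uniformly random variable $x$ of $Q$. In the $t$-fold clause-variable game we pick
independent random pairs $(Q_1,x_1),\ldots,(Q_t,x_t)$. One player sees the variables and answers with a bit for each.
The other sees the clauses and answers with a satisfying assignment for each. They win if, in every coordinate $b$, they
give the same value to $x_b$.

\begin{theorem}[\cite{AS98,ALMSS98,R98}]\label{th:raz}
There are a constant $0<\beta\leq1$ and a polynomial time reduction from 3SAT to formulas as above with the following properties.
Satisfiable formulas are mapped to satisfiable formulas. Unsatisfiable formulas are mapped to formulas for which, for every $t$,
no strategies win the $t$-fold game with probability more than $e^{-\beta t}$.
\end{theorem}

From now on, $\phi$ is an output of this reduction.

\subsection{Gaussian Space}

Random vectors $y,z\in\R^M$ are always independent standard Gaussians. For a bounded measurable $f:\R^M\to\R$ and
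$0<\theta\leq\pi/2$, let
\[ T_\theta f(y):=\E_z f(y\cos\theta+z\sin\theta). \]
This function is smooth, and $\nabla T_\theta f(y)=\cot\theta\cdot\E_z[f(y\cos\theta+z\sin\theta)\,z]$. Taking the inner product
with a unit vector, and using $\cot\theta\leq1/\theta$, we get
\begin{equation}\label{eq:smooth}
|\nabla T_\theta f(y)|\leq \|f\|_\infty/\theta .
\end{equation}
If $f$ is $K$-Lipschitz with respect to a seminorm, then so is $T_\theta f$.

\begin{lemma}[Maurey--Pisier \cite{P86}]\label{lm:mp}
If $f$ is smooth and Lipschitz, then for every real $t$,
\[ \E\exp\big(t(f(y\cos\theta+z\sin\theta)-f(y))\big)\leq \E\exp\big(t^2\theta^2|\nabla f(y)|^2/2\big). \]
If $f$ is $K$-Lipschitz in the Euclidean norm, smooth or not, the left side is at most $\exp(t^2\theta^2K^2/2)$.
\end{lemma}

\begin{proof}
Let $y_\omega=y\cos\omega+z\sin\omega$ and $z_\omega=-y\sin\omega+z\cos\omega$. For each $\omega$ these are independent standard Gaussians, and
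$f(y_\theta)-f(y)=\int_0^\theta\langle\nabla f(y_\omega),z_\omega\rangle\,d\omega$.
Apply Jensen's inequality to the average over $\omega$, and then integrate over $z_\omega$. For the last sentence,
approximate $f$ uniformly by smooth $K$-Lipschitz functions.
\end{proof}

\subsection{Almost Orthogonal Vectors}

\begin{lemma}[\cite{AGHP92}]\label{lm:code}
For every $t\geq1$ and $0<\xi<1$ there are a perfect square $m=O(t^2/\xi^2)$ and a map
$u:\{0,1\}^t\to\{\pm1/\sqrt m\}^m$, computable in time $\poly(m)$, such that
$|\langle u(\ell),u(\ell')\rangle|\leq\xi$ whenever $\ell\neq\ell'$.
\end{lemma}

We also use the following form of the Johnson bound.

\begin{lemma}\label{lm:johnson}
Suppose that $u_1,\ldots,u_L$ are unit vectors whose pairwise inner products are at most $1/(2r^2)$ in absolute value. If $|v|\leq1$ and
$|\langle v,u_t\rangle|\geq1/r$ for every $t$, then $L\leq2r^2$.
\end{lemma}

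\begin{proof}
Change signs so that $\langle v,u_t\rangle\geq 1/r$. Then $L^2/r^2\leq|\sum_tu_t|^2\leq L+L^2/(2r^2)$.
\end{proof}

\section{Short Lists Rarely Survive All Deletions}\label{sec:game}

Fix integers $r\geq2$ and $d\geq1$.

\begin{definition}[Configurations and views]
A {\em configuration} is a pair $X=(I,\tau)$, where $I=((Q_b,x_b))_{b\in[d]}$ is a sequence of clause-variable pairs and
$\tau\in\{0,\ldots,r\}^d$. In a random configuration, the pairs are independent random pairs, and $\tau$ is uniform and independent of $I$.

For $j\in[r]$, the {\em view} $V_j$ of $X$ is the $d$-tuple whose $b$-th entry is the clause $Q_b$ if $j\leq\tau_b$, and
the variable $x_b$ otherwise. We write $X_{-j}:=(V_{j'})_{j'\neq j}$.
\end{definition}

A {\em label} for a view gives a satisfying assignment to each clause entry and a bit to each variable entry.
No consistency between different entries is required. Given $I$, a label determines a value for $x_b$ in every coordinate $b$.
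We call the resulting string in $\{0,1\}^d$ the {\em word} of the label.

A {\em strategy with lists of size $L$} consists of functions $\Lambda_1,\ldots,\Lambda_r$. The function $\Lambda_j$ maps
$X_{-j}$ to a list of at most $L$ entries $(j',\ell)$, where $j'\neq j$ and $\ell$ is a label for $V_{j'}$.
The strategy {\em wins} on $X$ if there is a word that occurs in all $r$ lists.

\begin{theorem}\label{th:game}
If $\phi$ is unsatisfiable, a strategy with lists of size $L\geq1$ wins on a random configuration with probability at most
$L^2\exp(-\beta d/(64r^7))$.
\end{theorem}

Before proving the theorem, we establish an inequality about the vector $\tau$ alone. Let $\mu$ be the uniform measure
on $\{0,\ldots,r\}^d$. Let $m_j$ be the map that replaces the symbol $j$ by $j-1$ in every coordinate where it occurs.
A set is {\em $j$-insensitive} if membership of $\tau$ in it depends only on $m_j(\tau)$.

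\begin{lemma}\label{lm:bl}
Let $\kappa=1/(8r^4)$. If $A_j$ is $j$-insensitive for each $j\in[r]$, then
\[ \mu(A_1\cap\cdots\cap A_r)\leq\prod_{j=1}^r\mu(A_j)^{(1+\kappa)/r}. \]
\end{lemma}

\begin{proof}
Assume that the intersection is non-empty, and let $\tau$ be uniform on it. Let $H$ be the relative entropy of $\tau$ with
respect to $\mu$. Let $H_j$ be the relative entropy of $m_j(\tau)$ with respect to the image of $\mu$ under $m_j$. Then
\[ H=-\ln\mu(A_1\cap\cdots\cap A_r),\qquad H_j\geq-\ln\mu(A_j). \]
Write $p^b=(p^b_0,\ldots,p^b_r)$ for the law of $\tau_b$ given $\tau_{<b}$. Relative entropy is at most $\chi^2$-divergence, so
\[ \KL(p^b\,\|\,{\rm uniform})\leq(r+1)\sum_{t=0}^r\Big(p^b_t-\frac1{r+1}\Big)^2
\leq(r+1)^2\Big(\sum_{j=1}^r|p^b_j-p^b_{j-1}|\Big)^2 . \]
The chain rule, the Cauchy--Schwarz inequality and the bound $r(r+1)^2\leq4r^3$ give
\begin{equation}\label{eq:upper}
H\leq4r^3\sum_{j=1}^r\sum_{b=1}^d\E\,(p^b_j-p^b_{j-1})^2 .
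\end{equation}

Conditioning $\mu$ on the value of $m_j$ leaves a product measure. Call its $b$-th factor $\nu_b$. It is uniform on $\{j-1,j\}$ if
$m_j(\tau_b)=j-1$, and it is a point mass otherwise. By the chain rule and then by convexity,
\begin{align*}
H-H_j&=\sum_b\E\,\KL\big({\rm law}(\tau_b\mid\tau_{<b},m_j(\tau))\,\big\|\,\nu_b\big)\\
&\geq\sum_b\E\,\KL\big({\rm law}(\tau_b\mid\tau_{<b},m_j(\tau_b))\,\big\|\,\nu_b\big).
\end{align*}
Fix $b$ and $\tau_{<b}$, and let $q=p^b_{j-1}+p^b_j\leq1$. If $q>0$, Pinsker's inequality bounds the corresponding term below by
$2q\big((p^b_j-p^b_{j-1})/(2q)\big)^2$. In every case the term is at least $(p^b_j-p^b_{j-1})^2/2$.

Comparing with (\ref{eq:upper}), we find $H\leq8r^3\sum_j(H-H_j)$, that is, $\sum_jH_j\leq r(1-\kappa)H$.
Hence $H\geq\frac{1+\kappa}r\sum_jH_j$.
\end{proof}

The gain $\kappa$ over H\"older's inequality allows us to give two of the provers independent copies of $\tau$.

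\medskip
\begin{proof}[Of Theorem~\ref{th:game}]
Fix $I$. For a word $w$, let $A_{j,w}$ be the set of $\tau$ such that $w$ occurs in the $j$-th list for $(I,\tau)$, and let
$p_{j,w}=\mu(A_{j,w})$. Changing $\tau_b$ from $j$ to $j-1$ affects only the view $V_j$, so $A_{j,w}$ is $j$-insensitive.
Also $\sum_wp_{j,w}\leq L$, and therefore $\sum_w\prod_jp_{j,w}^{1/r}\leq L$ by the inequality of arithmetic and geometric means.
By Lemma~\ref{lm:bl}, the probability of winning given $I$ is at most
\[ \sum_w\prod_jp_{j,w}^{(1+\kappa)/r}\leq L\max_w(p_{1,w}p_{2,w})^{\kappa/r}\leq L\Big(\sum_wp_{1,w}p_{2,w}\Big)^{\kappa/r}. \]
By Jensen's inequality, the overall probability of winning is at most $L\,P^{\kappa/r}$, where $P:=\E_I\sum_wp_{1,w}p_{2,w}$.

Let $\tau,\tau'$ be independent and uniform. Then $P$ is the expected number of words common to the first list for $(I,\tau)$ and the second list
for $(I,\tau')$. Fix $\tau$ and $\tau'$, let
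\[ B=\{b:\tau_b=0\mbox{ and }\tau'_b=r\}, \]
and fix the pairs $(Q_b,x_b)$ with $b\notin B$. The first list now depends only on $(x_b)_{b\in B}$, and each of its entries assigns bits to these
variables. The second list depends only on $(Q_b)_{b\in B}$, and each of its entries gives satisfying assignments to these clauses.

Thus each of the $L^2$ choices of one position in each list defines strategies for the $|B|$-fold clause-variable game,
with an arbitrary answer when the position is empty. These strategies win whenever the two entries have the same word. By Theorem~\ref{th:raz},
\[ P\leq L^2\,\E e^{-\beta|B|}=L^2\Big(1-\frac{1-e^{-\beta}}{(r+1)^2}\Big)^d\leq L^2\exp\Big(-\frac{\beta d}{8r^2}\Big). \]
The theorem follows because $\kappa/r=1/(8r^5)$.
\end{proof}

\section{Large Deviations Imply a Large Gradient}\label{sec:gradient}

Say that $f:\R^M\to[0,1]$ is {\em $s$-split} if both $\{f\leq1/8\}$ and $\{f\geq7/8\}$ have Gaussian measure at least $e^{-s}$.
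It is essential for us that the bounds in the next lemma do not depend on $M$.

\begin{lemma}\label{lm:gradient}
Let $K,s\geq1$, and set $\lambda=4s+8$ and $\theta=1/(3K\lambda)$. If $f$ is $s$-split and $K$-Lipschitz in the Euclidean norm,
then $g=T_\theta f$ satisfies
\[ \pr_y\big[\,|\nabla g(y)|\geq1/\lambda\,\big]\geq\exp(-2K^2\lambda^2). \]
\end{lemma}

\begin{proof}
We first show that $g$ is rarely far from $f$. By Jensen's inequality and Lemma~\ref{lm:mp}, for every real $t$,
\[ \E\exp\big(t(g(y)-f(y))\big)\leq\exp\big(t^2/(18\lambda^2)\big). \]
Markov's inequality with $t=\pm9\lambda^2/8$ gives
\[ \pr\big[|g-f|\geq1/8\big]\leq2\exp(-9\lambda^2/128)\leq2e^{-s-2}\leq e^{-s}/2. \]
So each of the sets $\{g\leq1/4\}$ and $\{g\geq3/4\}$ has measure at least $e^{-s}/2$. It follows that
\[ \E\exp\big(\lambda(g(z)-g(y))\big)\geq\frac14e^{-2s}e^{\lambda/2}=\frac{e^4}4>13 . \]
Let $p$ be the probability in the statement. We have $|\nabla g|\leq K$ everywhere. By Lemma~\ref{lm:mp}, applied to $g$ with angle $\pi/2$,
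the same expectation is at most
\[ \E\exp\big(\pi^2\lambda^2|\nabla g|^2/8\big)\leq e^{\pi^2/8}+p\exp(2K^2\lambda^2). \]
Since $e^{\pi^2/8}<4$, the lemma follows.
\end{proof}

\section{Unsatisfiability Implies Concentration}\label{sec:conc}

\subsection{The Parameters}

Let $\psi:\R\to[-1,1]$ be the triangle wave of period 4 given by $\psi(t)=t$ on $[-1,1]$ and $\psi(t)=2-t$ on $[1,3]$.
It is odd and 1-Lipschitz. By the Berry--Esseen theorem there is an absolute constant $C_0\geq1$, which we take to be an integer, such that
for independent standard normal variables $\xi_1,\ldots,\xi_r$, every real $t$ and every $\eta>0$,
\begin{equation}\label{eq:be}
\pr\Big[\,\Big|\frac1{\sqrt r}\sum_j\psi(\xi_j)-t\Big|\leq\eta\Big]\leq C_0\Big(\eta+\frac1{\sqrt r}\Big).
\end{equation}
Given $k\geq2$, we fix the following parameters, in this order, for the rest of the paper:
\[ K=24C_0k,\qquad \eps=1/K,\qquad s=k+3,\qquad\lambda=4s+8,\qquad\theta=\frac1{3K\lambda}, \]
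\[ r=(12K^3\lambda^3)^2,\qquad d=\lceil64r^8/\beta\rceil,\qquad D=128k^2d . \]
Note that $1/\sqrt r\leq\eps/8$. We encode the labels of a view as distinct strings in $\{0,1\}^{3d}$, using three bits per entry.
Let $u$ and $m$ be given by Lemma~\ref{lm:code} with $t=3d$ and $\xi=1/(2r^2)$, and let $M=rDm$. All these integers are at most $\poly(k)$.

\subsection{The Tables}

A {\em full label} $a$ for a configuration $X$ gives a satisfying assignment to each clause $Q_b$. There are $7^d$ full labels.
A full label induces a label $a_j$ for each view $V_j$.

We write $y\in\R^M$ as $(y_{j,i})_{j\in[r],i\in[D]}$, with $y_{j,i}\in\R^m$. The blocks with first index $j$ form the $j$-th {\em layer} of $y$.
We write $y^{(j)}$ for $y$ with its $j$-th layer set to zero.

\begin{definition}[Tables]
The {\em table} of $(X,y)$ is the following function of a full label $a$ and an index $i\in[D]$:
\[ \Phi_{X,y}(a,i):=\frac1{\sqrt r}\sum_{j=1}^r\psi\big(\langle y_{j,i},u(a_j)\rangle\big). \]
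We also define seminorms on $\R^M$ by
\[ S_{a,i}(v):=\frac1{\sqrt r}\sum_{j=1}^r|\langle v_{j,i},u(a_j)\rangle|,\qquad \|v\|_X:=\max_{a,i}S_{a,i}(v). \]
\end{definition}

The properties of $\psi$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:lip}
\|\Phi_{X,y}-\Phi_{X,y'}\|_\infty\leq\|y-y'\|_X\leq|y-y'|
\end{equation}
and
\begin{equation}\label{eq:delete}
\|\Phi_{X,y}-\Phi_{X,y^{(j)}}\|_\infty\leq1/\sqrt r .
\end{equation}
Moreover $\Phi_{X,-y}=-\Phi_{X,y}$, and the table does not change when $4\sqrt m$ is added to a coordinate of $y$.

\subsection{The Concentration Theorem}

\begin{theorem}\label{th:conc}
Let $\phi$ be unsatisfiable. Suppose that for every configuration $X$ we are given measurable functions
$f_X,f_{X,1},\ldots,f_{X,r}:\R^M\to[0,1]$ such that
\begin{itemize}
\item $|f_X(y)-f_X(y')|\leq K\|y-y'\|_X$ for all $y,y'$;
\item $f_{X,j}(y)$ depends only on $X_{-j}$ and $y^{(j)}$;
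\item $\|f_X-f_{X,j}\|_\infty\leq2K/\sqrt r$.
\end{itemize}
Then $\pr_X[\,f_X\mbox{ is $s$-split}\,]<e^{-s}$.
\end{theorem}

\begin{proof}
Let $g_X=T_\theta f_X$ and $g_{X,j}=T_\theta f_{X,j}$. Fix $y\in\R^M$. We define a strategy for the game of Section~\ref{sec:game}.
The list $\Lambda_j$ contains $(j',\ell)$, where $j'\neq j$ and $\ell$ is a label for $V_{j'}$, if
\[ \theta\,\big|\big\langle(\nabla g_{X,j}(y))_{j',i},\,u(\ell)\big\rangle\big|\geq\frac1r\qquad\mbox{for some }i\in[D]. \]
This list depends only on $X_{-j}$. To bound its size, associate with $(j',i,\ell)$ the unit vector of $\R^M$ that has $u(\ell)$ in block $(j',i)$
and zeros elsewhere. These vectors have pairwise inner products at most $1/(2r^2)$ in absolute value. By (\ref{eq:smooth}),
$|\theta\nabla g_{X,j}(y)|\leq1$. So Lemma~\ref{lm:johnson} shows that the list has at most $2r^2$ entries.

We claim that the strategy wins on every $X$ for which $v:=\nabla g_X(y)$ satisfies $|v|\geq1/\lambda$.
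Since $g_X$ is $K$-Lipschitz in $\|\cdot\|_X$, its derivative in the direction $v$ satisfies
\[ |v|^2\leq K\|v\|_X . \]
Hence there are a full label $a$ and an index $i$ with $S_{a,i}(v)\geq1/(K\lambda^2)$.

Now take any $j\in[r]$, and let $v'=\nabla g_{X,j}(y)$. Applying (\ref{eq:smooth}) to $f_X-f_{X,j}$, we get
\[ |v-v'|\leq\frac{2K}{\theta\sqrt r}=\frac1{2K\lambda^2}. \]
By (\ref{eq:lip}), $S_{a,i}(v')\geq1/(2K\lambda^2)$. So some $j'$ satisfies
\[ \theta\,|\langle v'_{j',i},u(a_{j'})\rangle|\geq\frac{\theta}{2K\lambda^2\sqrt r}=\frac{2K}r\geq\frac1r . \]
We have $j'\neq j$, because $g_{X,j}$ does not depend on the $j$-th layer. Thus $(j',a_{j'})$ belongs to $\Lambda_j$.
The labels $a_1,\ldots,a_r$ all have the same word, so this word occurs in every list. This proves the claim.

By Theorem~\ref{th:game} and the choice of $d$, for every $y$,
\[ \pr_X\big[\,|\nabla g_X(y)|\geq1/\lambda\,\big]\leq4r^4e^{-r}. \]
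Average over a Gaussian $y$. By (\ref{eq:lip}), each $f_X$ is $K$-Lipschitz in the Euclidean norm, so Lemma~\ref{lm:gradient} gives
\[ \pr_X[\,f_X\mbox{ is $s$-split}\,]\cdot\exp(-2K^2\lambda^2)\leq4r^4e^{-r}. \]
The theorem follows, since $s+2K^2\lambda^2\leq r/2$ and $\ln(4r^4)<r/2$.
\end{proof}

\section{The PCP Construction}\label{sec:pcp}

\subsection{The Metric Space}

Let $\delta=1/(M\sqrt r)$ and let $\Gamma=(\delta\Z/4\sqrt m\,\Z)^M$. This finite grid is well defined because $1/\delta$ and $\sqrt m$ are integers.
For $y\in\R^M$, let $[y]\in\Gamma$ be obtained by rounding each coordinate to the nearest multiple of $\delta$ and reducing modulo $4\sqrt m$.
By periodicity, tables are defined for elements of $\Gamma$, and (\ref{eq:lip}) gives
\begin{equation}\label{eq:round}
\|\Phi_{X,y}-\Phi_{X,[y]}\|_\infty\leq1/\sqrt r .
\end{equation}

A {\em point} is a pair $v=(X,y)$ with $y\in\Gamma$, and its {\em antipode} is $-v=(X,-y)$. The {\em weight} $\wt(A)$ of a set of points is the probability that
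$(X,[y])\in A$, for a random configuration $X$ and a Gaussian $y$. We write $\wt_X(A)$ for the same probability with $X$ fixed.

We connect points by two kinds of links.
\begin{itemize}
\item The points $(X,y)$ and $(X,y')$ are joined by a link of length $\|\Phi_{X,y}-\Phi_{X,y'}\|_\infty$.
\item The points $(X,y)$ and $(X',y)$ are joined by a link of length zero if, for some $j$, the $j$-th layer of $y$ is zero and $X_{-j}=X'_{-j}$.
\end{itemize}
Let $\rho$ be the shortest-path distance, which may be zero or infinite between distinct points. The map $v\mapsto-v$ preserves $\rho$ and every $\wt_X$.
There are $n^{\poly(k)}$ points, and the lengths are rationals with a common denominator of size $\poly(k)$. So $\rho$ can be computed in time $n^{\poly(k)}$.

The next two lemmas contain all that we need about this space.

\begin{lemma}[Completeness]\label{lm:complete}
Suppose that $\phi$ has a satisfying assignment, and let $a^X$ be the full label that it induces on $X$. For $i\in[D]$ define
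$F_i(X,y):=\Phi_{X,y}(a^X,i)$. Then $F_i(-v)=-F_i(v)$ and $|F_i(v)-F_i(v')|\leq\rho(v,v')$ for all points $v,v'$.
\end{lemma}

\begin{proof}
The first assertion holds because $\psi$ is odd. It suffices to check the second one on links. For links of the first kind it is immediate.
For a link of the second kind, the $j$-th term of $F_i$ is zero at both ends. Every other term is the same at both ends,
because $a^X_{j'}$ depends only on the view $V_{j'}$.
\end{proof}

\begin{lemma}[Soundness]\label{lm:sound}
Suppose that $\phi$ is unsatisfiable, and let $A$ be a set of points with $\wt(A)\geq2^{-k-2}$. Then there is a configuration $X$ such that
\[ \wt_X(A)\geq e^{-s}\qquad\mbox{and}\qquad\wt_X\big(\{v:\rho(v,A)\geq\eps\}\big)<e^{-s}. \]
\end{lemma}

\begin{proof}
For a point $v$, let $\bar f(v)=\min\{1,K\rho(v,A)\}$. For $y\in\R^M$, define
\[ f_X(y):=\min\Big\{1,\ \min_{y'\in\Gamma}\big(\bar f(X,y')+K\|\Phi_{X,y}-\Phi_{X,y'}\|_\infty\big)\Big\},\qquad
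f_{X,j}(y):=\bar f\big(X,[y]^{(j)}\big). \]
The links of the first kind ensure that $f_X$ agrees with $\bar f(X,\cdot)$ on the grid. Also,
\[ |f_X(y)-f_X(y')|\leq K\|\Phi_{X,y}-\Phi_{X,y'}\|_\infty\qquad\mbox{for all }y,y'\in\R^M . \]
Together with (\ref{eq:lip}), this gives the first hypothesis of Theorem~\ref{th:conc}. Together with (\ref{eq:delete}) and (\ref{eq:round}),
it gives the third. The links of the second kind give the second.

Since $\wt(A)\geq2e^{-s}$, we have $\wt_X(A)\geq e^{-s}$ with probability at least $e^{-s}$ over $X$. By Theorem~\ref{th:conc},
there is such an $X$ for which $f_X$ is not $s$-split. By (\ref{eq:round}),
\[ |f_X(y)-\bar f(X,[y])|\leq K/\sqrt r\leq1/8 . \]
So $f_X(y)\leq1/8$ whenever $(X,[y])\in A$, and the set $\{f_X\leq1/8\}$ has measure at least $e^{-s}$. Hence $\{f_X\geq7/8\}$ has measure less than $e^{-s}$.
This last set contains every $y$ with $\rho((X,[y]),A)\geq\eps$.
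\end{proof}

To obtain unweighted instances, we replace each point by several copies. The weight of a point is the probability of its configuration times a
product of $M$ one-dimensional Gaussian probabilities, each at least $2^{-\poly(k)}$. It can be approximated within a factor $1.1$
in time $n^{\poly(k)}$ by numerical integration. We can therefore choose an integer $Z=n^{\poly(k)}$ and compute a number of {\em copies} $n(v)$ for
each point, so that
\begin{equation}\label{eq:copies}
k2^{k+1}\leq Z\wt(v)\leq n(v)\leq2Z\wt(v).
\end{equation}

\subsection{The Graph}

Call a point $(X,y)$ {\em good} if, for every full label $a$, at most $D/(4k)$ indices $i$ satisfy $|\Phi_{X,y}(a,i)|<\eps$.

\begin{lemma}\label{lm:good}
The good points have weight at least $3/4$.
\end{lemma}

\begin{proof}
Fix $X$ and $a$, and let $y$ be Gaussian. The values $\Phi_{X,y}(a,i)$, for $i\in[D]$, are independent. By (\ref{eq:be}), each lies in
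$[-2\eps,2\eps]$ with probability at most $3C_0\eps=1/(8k)$. By Hoeffding's inequality, more than $D/(4k)$ of them lie in this interval with probability at most
$\exp(-D/(32k^2))=e^{-4d}$. Take a union bound over the $7^d$ full labels, and use (\ref{eq:round}).
\end{proof}

\begin{proof}[Of Theorem~\ref{th:main}]
Call two points $v,v'$ {\em opposite} if $\rho(-v,v')<\eps$. This relation is symmetric. If some good point is opposite to itself,
we output a clique on $2^k$ vertices. Otherwise, the vertices of $G$ are the copies of the good points, and two vertices are adjacent if their points are opposite.

\paragraph{Completeness}
Suppose that $\phi$ is satisfiable. By Lemma~\ref{lm:complete}, opposite points satisfy $|F_i(v)+F_i(v')|<\eps$. So none of the $2D$ sets
\[ \{v:F_i(v)\geq\eps\},\qquad\{v:F_i(v)\leq-\eps\}\qquad(i\in[D]) \]
contains a pair of opposite points, equal or not. Every good point lies in at least $(1-\frac1{4k})D$ of these sets.
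In particular, no good point is opposite to itself, and
\[ \chi_f(G)\leq\frac{2}{1-1/(4k)}\leq2+\frac1k . \]
By averaging, there is an $i$ whose two sets cover at least $(1-\frac1{4k})N$ vertices. These vertices induce a bipartite graph.

\paragraph{Soundness}
Suppose that $\phi$ is unsatisfiable. If we output a clique, there is nothing to prove. Otherwise $N\geq3Z/4$, by Lemma~\ref{lm:good} and (\ref{eq:copies}).
Take a set of more than $2^{-k}N$ vertices, and let $A$ be the set of their points. Then $\wt(A)\geq\frac38\cdot2^{-k}$, so Lemma~\ref{lm:sound} applies.
For the configuration $X$ that it provides,
\[ \wt_X(-A)=\wt_X(A)>\wt_X\big(\{v:\rho(v,A)\geq\eps\}\big). \]
Hence some point of $-A$ is at distance less than $\eps$ from $A$. So $A$ contains two opposite points, which are distinct, and our set of vertices contains an edge.
\end{proof}

\subsection{The One-Free-Bit Test}

The proof string $\pi$ assigns a value in $\{-1,1\}$ to every point. If the construction above outputs a clique because a good point is opposite to itself,
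then $\phi$ is unsatisfiable and the verifier rejects. Otherwise it runs the following test.

\medskip
\noindent\fbox{\begin{minipage}{4.9in}
One-Free-Bit-Test $(\pi)$\\
\hspace*{1em}choose a random vertex of $G$, and let $v$ be its point\\
\hspace*{1em}{\bf accept} if and only if, for every point $v'$ with $\rho(v,v')<\eps$,\\
\hspace*{2em}$\pi(v')=\pi(v)$ and $\pi(-v')=-\pi(v)$
\end{minipage}}
\medskip

The vertex is chosen by reducing a random $\lceil\log_2N\rceil$-bit number modulo $N$. Each vertex is then chosen with probability at most $2/N$.

\medskip
\begin{proof}[Of Theorem~\ref{th:pcp}]
An accepted pattern of answers is determined by $\pi(v)$, so the test has one free bit.

If $\phi$ is satisfiable, let $\pi$ be the sign of $F_i$, with an arbitrary value where $F_i=0$. By Lemma~\ref{lm:complete}, the test accepts whenever $|F_i(v)|\geq\eps$.
Since $v$ is always good, this has probability at least $1-1/(4k)$ for some $i$.

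If $\phi$ is unsatisfiable, fix any $\pi$. Suppose that the test accepts at two opposite points $v$ and $v'$. The test at $v$ gives $\pi(-v)=-\pi(v)$,
and the test at $v'$ gives $\pi(-v)=\pi(v')$. So the accepting vertices form two independent sets, according to the value of $\pi$.
By Theorem~\ref{th:main}, the test accepts with probability at most $4\cdot2^{-k}$. To finish, use $k+2$ in place of $k$.
\end{proof}

\subsection{Directed Graphs}

We now replace the antipodal map by a symmetry of order $h$. Identify the first $h$ indices of $[D]$ with $\Z_h$. Let $\sigma$ be the map on points
that moves the block $y_{j,i}$ to position $(j,i+1)$, for all $j\in[r]$ and $i\in\Z_h$, and changes nothing else.
It preserves $\rho$ and every $\wt_X$, and $\sigma^h$ is the identity.

\medskip
\begin{proof}[Of Theorem~\ref{th:digraph}]
The vertices are the copies of all the points, so $N\geq Z$. There is an arc from a copy of $v$ to a different vertex that is a copy of $v'$ if $\rho(\sigma v,v')<2\eps$.

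\paragraph{Completeness}
Put $v$ in class $t$ if $F_t(v)\geq F_i(v)+4\eps$ for every $i\in\Z_h$ other than $t$. For a Gaussian $y$, two of the independent values
$\Phi_{X,y}(a^X,i)$ are within $6\eps$ of each other with probability at most $7C_0\eps\leq1/k$, by (\ref{eq:be}).
By (\ref{eq:round}) and a union bound, the points in no class have weight at most $h^2/(2k)$. They have at most $h^2N/k$ copies.

Suppose that $v$ is in class $t$ and $\rho(\sigma v,v')<2\eps$. Since $F_{i+1}(\sigma v)=F_i(v)$, for every $i\neq t$ in $\Z_h$ we have
\[ F_{t+1}(v')>F_t(v)-2\eps\geq F_i(v)+2\eps>F_{i+1}(v'). \]
So the only class that can contain $v'$ is $t+1$.

\paragraph{Soundness}
Let $U$ be a set of more than $2^{-k}N$ vertices, and let $A$ be the set of points with at least $h$ copies in $U$. By (\ref{eq:copies}), the other points account for
at most $2^{-k-1}N$ vertices of $U$. Hence $\wt(A)\geq2^{-k-2}$.

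Take $X$ from Lemma~\ref{lm:sound}. Since $he^{-s}<1$, a union bound gives a point $v$ such that $\rho(\sigma^tv,A)<\eps$ for every $t\in\Z_h$.
Choose $v_t\in A$ at distance less than $\eps$ from $\sigma^tv$. Then $\rho(\sigma v_t,v_{t+1})<2\eps$ for every $t$.
We can pick distinct copies of $v_0,\ldots,v_{h-1}$ in $U$, and they form a directed cycle.
\end{proof}

\subsection{Inapproximability Results}

\begin{proof}[Of Corollary~\ref{cor}]
Let $k=\lceil\log_2n\rceil$, with $n$ large. The reductions run in quasi-polynomial time, and $\log_2N\leq k^{C+1}$.
With $c=1/(4C+4)$ we have $(\log_2N)^c\leq k^{1/4}$.

Part 1 follows directly from Theorem~\ref{th:main}. So does Part 2, because $\chi(G)\leq(1+\ln N)\chi_f(G)$ \cite{L75} and $\chi(G)\geq N/\alpha(G)$.

In the two cases of Theorem~\ref{th:main}, the minimum vertex cover has size at most $(1+1/k)N/2$ and at least $(1-2^{-k})N$, respectively.
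The ratio is $2-O(1/k)$. The minimum odd cycle transversal has size at most $N/k$ and at least $(1-2^{1-k})N$, respectively.

In the first case of Theorem~\ref{th:digraph}, the smallest class and the unclassified vertices together meet every directed cycle.
There are at most $(1/h+h^2/k)N$ such vertices. In the second case, at least $(1-2^{-k})N$ vertices are needed to meet all cycles of length $h$.
For fixed $h$, take the vertex sets of these cycles as hyperedges. This gives a ratio of $h-O_h(1/k)$ for Vertex Cover in $h$-uniform hypergraphs.
Taking $h=\lfloor k^{1/3}\rfloor$ gives a ratio of $\Omega(k^{1/3})$ for Directed Feedback Vertex Set.

Finally, split each vertex into an entry vertex and an exit vertex, joined by one arc. This doubles the number of vertices, and the minimum
feedback arc set of the new graph has the same size as the minimum feedback vertex set of the old one \cite{ENSS98}.
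\end{proof}

\end{document}
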